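\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ra}{\rightarrow}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The least exponent of a Prym-Tyurin variety of Hecke type}
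\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z \ra \PP^1$ be a Galois covering with group $G$ and let $X$ be a quotient of $Z$. The Hecke correspondences between the quotients of $Z$ produce curves in the Jacobian $JX$, and many Prym-Tyurin varieties have been constructed from them. We prove a converse: if the covering is generic and has sufficiently many branch points, then every curve of bounded class in $JX$ is homologous to a sum of such curves. So the least effective multiple of the minimal class, in any family of Prym-Tyurin varieties of this type, is an invariant of a lattice with $G$-action. In particular, in large dimension the generic Prym-Tyurin varieties of types $E_6$, $E_7$ and $E_8$ have least exponent $6$, $12$ and $60$.
\end{abstract}

\maketitle

\section{Introduction}

A principally polarized abelian variety $(P,\Xi)$ of dimension $g$ is a {\it Prym-Tyurin variety of exponent} $m$ if it embeds into the Jacobian of a curve $C$ in such a way that the canonical polarization induces $m\Xi$. We allow $C$ to be disconnected. The dual map then sends $C$ to an effective cycle in $P$ whose class is $m$ times the {\it minimal class} $\Xi^{g-1}/(g-1)!$. Every $(P,\Xi)$ has many such presentations, and the invariant of interest is the least exponent which occurs.

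Upper bounds for it come from constructions. Kanev \cite{k} obtained Prym-Tyurin varieties from coverings of $\PP^1$ whose monodromy group is a Weyl group. Carocca, Lange, Rodr\'iguez and Rojas \cite{clrr} developed a method which applies to arbitrary finite groups, by means of idempotents of Hecke algebras. A construction does not tell whether its exponent is the least one, and often it is not: for instance, the method of \cite{clrr} presents certain products of Jacobians with arbitrarily large exponents \cite{clrr2}.

Lower bounds require control of all curves on $P$. Exponents $1$ and $2$ are described by the theorems of Matsusaka-Ran \cite[11.8.1]{bl} and Welters \cite{w}. Recently Engel, de Gaay Fortman and Schreieder \cite{egfs1,egfs2} found obstructions to the algebraicity of multiples of the minimal class which use regular matroids. They showed that the exponent $6$ of the $E_6$-construction, which yields the general abelian sixfold \cite{adfio}, is optimal there. Engel and Schreieder \cite{es} proved that every exponent of a very general $(P,\Xi)$ is divisible by all primes $p \leq g/2$. These obstructions detect primes, not their powers, and they require a degeneration of a special kind.

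In this paper we determine the least effective multiple of the minimal class for every family which comes from Galois coverings of $\PP^1$, as soon as the number of branch points is large. The answer is that no curve does better than the curves given by Hecke correspondences.

To state this precisely, let $G \neq 1$ be a finite group, $S$ a finite $G$-set and $\pi: Z \ra \PP^1$ a connected Galois covering with group $G$. Put $X = Z \times_G S$, so that $X = Z/H$ if $S = G/H$. Let $V$ be the orthogonal complement of the invariants in $\QQ^S$, and let $L \subset V$ be the orthogonal projection of $\ZZ^S$. The algebra
$$
\cH = \End_G(V)
$$
maps to $\End_\QQ(JX)$. For $S = G/H$ it is the Hecke algebra of $H$ in $G$ without the factor belonging to the trivial representation. A vector $w \in L$ with stabilizer $G_w$ defines a correspondence from $Z/G_w$ to $X$, and so a map $Z/G_w \ra JX$. We call the image cycle a {\it Hecke curve}. The Abel-Prym-Tyurin curves of \cite{k} and \cite{clrr} are of this form.

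The homology class of a $1$-cycle $C$ on $JX$ is equivalent to a symmetric endomorphism $\alpha(C)$ of $JX$, the minimal class corresponding to the identity. For a Hecke curve it is
$$
a_w = \sum_{w' \in Gw} w' \otimes w' \in \cH,
$$
where $w \otimes w$ denotes the map $v \mapsto (w,v)w$. We write $\alpha(C) \leq M$ if all eigenvalues of $\alpha(C)$ are at most $M$. We call the covering {\it generic} if its branch points are complex numbers which are algebraically independent over $\QQ$. We call it {\it $N$-branched} if the conjugacy classes which occur as local monodromy at $N$ or more branch points generate $G$.\\

\noindent
{\bf Theorem A.} {\it Given $G$, $S$ and a positive integer $M$, there is an integer $N$ with the following property. If $\pi$ is generic and $N$-branched, then every effective $1$-cycle $C$ on $JX$ with $\alpha(C) \leq M$ is homologous to a sum of Hecke curves.}\\

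Nothing is assumed about the genus, the gonality or the singularities of $C$. For Prym-Tyurin varieties the theorem gives the following formula.\\

\noindent
{\bf Theorem B.} {\it Given $G$, $S$ and $q$, there is an integer $N$ with the following property. Let $\pi$ be generic and $N$-branched, and let $e \in \cH$ be a nonzero symmetric idempotent whose image $P \subset JX$ is a Prym-Tyurin variety of exponent $q$. Then the least $m \geq 1$ for which $m$ times the minimal class of $P$ is effective equals the least $m \geq 1$ for which $mq\,e$ is a sum of elements $a_w$ with $w \in L \cap eV$.}\\

The second number involves no geometry and can be found by a finite search. For generic coverings with many branch points, all with local monodromy in the indicated conjugacy class, we obtain the following values.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$G$ & lattice & local monodromy & least $m$ \\ \hline
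$W(D_n)$, $n \geq 4$ & $D_n^*$ & reflections & $2$ \\
$W(E_6)$ & $E_6^*$ & reflections & $6$ \\
$W(E_7)$ & $E_7^*$ & reflections & $12$ \\
$W(E_8)$ & $E_8$ & reflections & $60$ \\
$Co_0$ & Leech & involutions of trace $8$ & $32760$ \\ \hline
\end{tabular}
\end{center}
\smallskip

\noindent
In the first four rows this is also the least exponent, and it is the Dynkin index of the corresponding Lie algebra. The first row is classical, and the second is known in dimension $6$ by \cite{egfs2}. To our knowledge the other three are new. The exponents $6$ and $12$ found in \cite{clrr} for the rotation subgroups of $W(E_6)$ and $W(E_7)$ are optimal as well.

Let us say what is not proved. The integer $N$ depends on $M$, so the results concern effective cycles and do not decide which classes are differences of effective ones. The least exponent of a general principally polarized abelian variety of dimension $g \geq 7$ remains unknown.

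The idea of the proof is to let the branch points collide in $k$ clusters. The limit of $JX$ is semi-abelian, and its abelian part contains the Jacobian of a covering $X'$ which does not depend on $k$. The limit of $C$ projects to a cycle on $JX'$ with a bounded number of moduli. For large $k$ it is therefore independent of the position of some cluster. Moving this cluster produces correspondences between $Z'$, the Galois covering belonging to $X'$, and the components of the limit. An estimate on the dual graph bounds their degree. Finally, correspondences of bounded degree with a generic covering are combinations of Hecke correspondences which are orthogonal to each other.

Moving a node and comparing extension classes is an idea of Bardelli and Pirola \cite{bp}; see also \cite{np} and \cite{gfs}. These papers study curves of small genus on generic Jacobians, their powers, and Prym varieties. The use of many nodes replaces a hypothesis on the genus. On the way we show that $\End_\QQ(JX) = \cH$. Statements of this kind are known from infinitesimal and monodromy arguments (compare \cite{cgt} and \cite{lls}), and we include a short proof of the form we need.

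Section \ref{S:2} contains the notation and two lemmas on coverings with many branch points. In Section \ref{S:3} we treat correspondences of bounded degree. The degeneration is carried out in Section \ref{S:4}, where Theorems A and B are proved. Section \ref{S:5} is devoted to the examples. Unless stated otherwise, curves are smooth, projective and defined over $\CC$.

\section{Preliminaries}\label{S:2}

\subsection{Curves and endomorphisms}
For a homomorphism $f$ between principally polarized abelian varieties we denote by $f^\dagger$ its dual. If $x$ is a finite map of connected curves, then $(x_*)^\dagger = x^*$ and $x_*x^* = \deg x$ on Jacobians.

A map from a possibly disconnected curve $C$ to a principally polarized abelian variety $(A,\Theta)$ induces $f: JC \ra A$. We put
$$
\alpha(C) = ff^\dagger \in \End(A).
$$
Up to sign, this is the endomorphism associated to $C$ and $\Theta$ in \cite[Sections 5.4 and 11.6]{bl}. It is obtained by contracting the class $[C] \in H_2(A,\ZZ) = \bigwedge^2 H_1(A,\ZZ)$ with the polarization, so $[C]$ and $\alpha(C)$ determine each other. The eigenvalues of $\alpha(C)$ are real and non-negative, and its analytic trace is $\Theta \cdot C$. The class of $C$ is $m$ times the minimal class if and only if $\alpha(C) = m$.

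\subsection{Hecke curves}
We let $G$ act on $Z$ from the right and write the points of $X$ as $[z,s]$, with $[zg,s] = [z,gs]$. The components of $X$ correspond to the orbits of $G$ in $S$. For a second finite $G$-set $T$, a $G$-map $\QQ^T \ra \QQ^S$ induces an element of $\Hom_\QQ(J(Z \times_G T), JX)$. This is compatible with composition and takes transposes to duals. Maps which factor through a trivial representation induce zero, since $J\PP^1 = 0$. This defines the action of $\cH$ on $JX$.

For $w \in \ZZ^S$ consider the map
$$
u_w: Z \ra \Pic(X), \qquad u_w(z) = \sum_{s \in S} w(s)[z,s].
$$
It satisfies $u_w(zg) = u_{gw}(z)$. We use the same letter for the induced homomorphism $JZ \ra JX$, which only depends on the projection of $w$ to $V$. By linearity we get $u_w \in \Hom_\QQ(JZ,JX)$ for all $w \in V$, and
\begin{equation}\label{eq:u}
u_w g_* = u_{gw}, \qquad a u_w = u_{aw} \quad (a \in \cH), \qquad u_w u_w^\dagger = |G_w|\, a_w.
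\end{equation}
For $w \in L$ the element $u_w$ is a homomorphism. It comes from a map $Z \ra JX$, unique up to translation, which factors through $Z/G_w$. This is the Hecke curve of $w$, and by \eqref{eq:u} its endomorphism is $a_w$.

Let $\Phi \subset \ZZ^S \cap V$ be the set of differences $s - s'$ of elements of $S$ lying in the same orbit. For $\lambda \in \Phi$ the map $u_\lambda$ takes values in $JX$. Since $\Phi$ spans $V$, the element
\begin{equation}\label{eq:h}
h = \sum_{\lambda \in \Phi} u_\lambda u_\lambda^\dagger
\end{equation}
is positive definite on $V$ and so invertible in $\cH$. In particular the images of the $u_\lambda$ generate $JX$.

\subsection{Coverings with many branch points}
Join a base point to the $b$ branch points by arcs which meet only at the base point. Then $\pi$ is described by a tuple $(\gamma_1, \ldots, \gamma_b)$ of nontrivial elements which generate $G$ and have product $1$. We call any tuple with these properties a {\it generating tuple}.

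\begin{lem}\label{lem:integral}
Suppose $\pi$ is $n$-branched and $w \in V \setminus L$. Then the image of
$$
u_w: H_1(Z,\ZZ) \ra H_1(X,\QQ/\ZZ)
$$
cannot be generated by fewer than $n/|G| - |S| - 1$ elements.
\end{lem}

\begin{proof}
Replacing $w$ by a multiple, we may assume that $w \notin L$ and $pw \in L$ for a prime $p$. Let $x \in \ZZ^S$ project to $pw$. Then $x$ is not $G$-invariant modulo $p$, and we have to bound the rank of $u_x: H_1(Z,\ZZ) \ra H_1(X,\FF_p)$ from below.

Some conjugacy class which occurs at least $n$ times contains an element that moves $x$ modulo $p$. One element $\gamma$ of this class occurs at least $n/|G|$ times in the tuple, and $(1-\gamma)gx \not\equiv 0 \pmod p$ for some $g \in G$.

The preimage of the arcs is the $1$-skeleton of a cell decomposition of $X$ with $|S|$ two-cells. The edges over the $i$-th arc are indexed by $S$, and two of them end at the same point if and only if they lie in the same orbit of $\gamma_i$. The same holds for $Z$, with $G$ in place of $S$. If $\gamma_i = \gamma_j = \gamma$ with $i \neq j$, the chain equal to $(1-\gamma)g$ over the $i$-th arc and to $-(1-\gamma)g$ over the $j$-th arc is a cycle on $Z$. Its image in $X$ is $\pm(1-\gamma)gx$ over the same two arcs. Modulo $p$ these images span a space of cycles of dimension at least $n/|G| - 1$, whereas the space of boundaries has dimension at most $|S|$.
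\end{proof}

Every nonzero vector of $V$ has a rational multiple outside $L$. So for $n > |G|(|S|+1)$ the map $w \mapsto u_w$ is injective on $V$, and by \eqref{eq:u} the algebra $\cH$ acts faithfully on $JX$. We assume this inequality from now on.

\begin{lem}\label{lem:factors}
Let $c_0 = 1/(3|G|^2)$. If $n$ is sufficiently large and $\pi$ is generic and $n$-branched, then every nonzero abelian subvariety of $JZ$ or of $JX$ has dimension at least $c_0n$.
\end{lem}

\begin{proof}
Every simple factor of $JX$ occurs in $JZ$, so it suffices to consider $JZ$. Write the kernel of the trace on $\pi_*\mathcal O_Z$ as $\bigoplus \mathcal O(-k_i)$. Then the kernel of the trace on $\pi_*\omega_Z$ is $\cE = \bigoplus \mathcal O(k_i-2)$, and $H^0(\cE) = H^0(\omega_Z)$. Let $k$ be the least of the $k_i$ and $y$ the coordinate of $\PP^1$. There is a function $\varphi \notin \CC(y)$ on $Z$ of degree at most $k|G|$. The field $\CC(y,\varphi)$ defines a nontrivial intermediate covering of genus at most $k|G|^2$. A nontrivial intermediate covering has at least $n$ branch points, so the Hurwitz formula gives
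$$
k \geq \frac{n - 2|G|}{2|G|^2}.
$$
For large $n$ the bundle $\cE$ is therefore globally generated, and $k - 1 \geq c_0n$.

A nonzero abelian subvariety $A \subset JZ$ and its complement give a decomposition $H^0(\omega_Z) = W \oplus W'$ with $\dim W = \dim A$. Since $\pi$ is a generic point over $\overline \QQ$ of its Hurwitz space, $A$ deforms with every small motion of the branch points. By the usual formula for the differential of the period map, every element of $H^1(Z,T_Z)^G$ annihilates the products $\omega\omega'$ with $\omega \in W$ and $\omega' \in W'$. This means that $\sum_{g \in G} g^*(\omega\omega') = 0$.

Let $\cF$ and $\cF'$ be the subsheaves of $\cE$ generated by $W$ and $W'$. Their sum is $\cE$. At the generic point of $\PP^1$ they are orthogonal for the trace form, which is nondegenerate on $\cE$. Hence $\cE = \cF \oplus \cF'$ and $W = H^0(\cF)$. So $\cF$ is a nonzero sum of some of the $\mathcal O(k_i-2)$, and $\dim A \geq k-1$.
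\end{proof}

\section{Correspondences of bounded degree}\label{S:3}

For a connected curve $C$ let $D_d(C) \subset JC$ be the closed set of classes of differences of two effective divisors of degree $d$. The aim of this section is the following result.

\begin{thm}\label{thm:corr}
Given $G$, $S$, $d$ and $M$, the following holds for all sufficiently large $n$. Let $\pi$ be generic and $n$-branched, with at most $2|G|n$ branch points. Let $C$ be a connected curve and $f: JC \ra JX$ a nonzero homomorphism with $ff^\dagger \leq M$. Suppose there are an integer $1 \leq \nu \leq M$ and points $\kappa_\lambda \in JC$ such that
\begin{equation}\label{eq:hyp}
\nu f^\dagger (u_\lambda(z)) + \kappa_\lambda \in D_d(C) \qquad \mbox{for all } \lambda \in \Phi \mbox{ and } z \in Z.
\end{equation}
Then $ff^\dagger$ is a sum of elements $a_w$ with $w \in L$.
\end{thm}

Condition \eqref{eq:hyp} bounds the degree of a correspondence on one side. The first of the following two lemmas will bound it on the other side.

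\subsection{A trace inequality}
Let $\varphi: \widetilde C \ra \PP^1$ be a connected Galois covering with group $\Gamma$, and let $B$ be any connected curve. The group $\Gamma$ acts freely on the set of nonconstant maps $x: B \ra \widetilde C$. For a finite formal sum $D = \sum n_x x$ of such maps with integer coefficients, put
$$
D_* = \sum n_x x_*: JB \ra J\widetilde C, \qquad |D| = \sum |n_x|.
$$
Let $\delta(D)$ be the largest degree of a map occurring in $D$. In this section $\tr$ denotes the trace on the first rational homology.

\begin{lem}\label{lem:trace}
Let $\varepsilon \in \QQ[\Gamma]$ be a sum of distinct primitive central idempotents, each of which has an image of dimension at least $R$ in $J\widetilde C$. If $D \neq 0$ and $\varepsilon D = D$, then
$$
\tr(D_*D_*^\dagger) \geq 2\left(R - |\Gamma|\,|D|^2\right)\delta(D).
$$
\end{lem}

\begin{proof}
Suppose first that $x' \notin \Gamma x$. By the Lefschetz formula, $\tr(x_*x'^*)$ is $\deg x + \deg x'$ minus the number of coincidences of $x$ and $x'$, counted with multiplicities. This number is at most the number of coincidences of the distinct functions $\varphi x$ and $\varphi x'$, which is $|\Gamma|(\deg x + \deg x')$. So the pairs of maps from different orbits contribute at most $2|\Gamma||D|^2\delta(D)$ in absolute value.

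The part of $D$ in one orbit is $\xi x$ with $\xi \in \ZZ[\Gamma]$ and $\varepsilon\xi = \xi$. It contributes $\deg x \cdot \tr(\xi\xi^\dagger)$. Let $\chi$ be a complex irreducible character belonging to $\varepsilon$. If $\chi$ has $l$ Galois conjugates and multiplicity $m_\chi$ in $H_1(\widetilde C,\CC)$, then $l\,m_\chi\,\chi(1) \geq 2R$ and $l\chi(1)^2 \leq |\Gamma|$. Hence for $\xi \neq 0$,
$$
\tr(\xi\xi^\dagger) = \sum_\chi m_\chi\, \chi(\xi\xi^\dagger) \geq \frac{2R}{|\Gamma|}\sum_\chi \chi(1)\chi(\xi\xi^\dagger) = 2R\sum_{\sigma \in \Gamma}\xi_\sigma^2 \geq 2R.
$$
One of the orbits consists of maps of degree $\delta(D)$, which gives the assertion.
\end{proof}

\subsection{Independence of the lifts}

\begin{lem}\label{lem:indep}
Given $r$ and $\delta$, there is an integer $n_0$ with the following property. Let $\pi$ be generic and $n$-branched with $n > n_0$. Let $\widehat C$ be a connected curve and $z_1, \ldots, z_r: \widehat C \ra Z$ nonconstant maps such that the functions $y_j = \pi z_j$ are distinct and of degree at most $\delta$. Then

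{\em (a)} $z_{j*}z_l^* = 0$ for $j \neq l$;

{\em (b)} the cokernel of $(z_{j*})_j: H_1(\widehat C,\ZZ) \ra H_1(Z,\ZZ)^r$ is generated by $n_0$ elements.
\end{lem}

\begin{proof}
Let $Y$ be the normalization of the image of $\widehat C$ in $(\PP^1)^r$. This image has bounded degree. So $Y$ and the maps $y_j: Y \ra \PP^1$ are defined over an algebraically closed field $F \subset \CC$ whose transcendence degree is at most some $t = t(r,\delta)$.

All but at most $t$ of the branch points form a set $I$ which is algebraically independent over $F$. Call $\beta \in I$ {\it free} if no other branch point is both transcendental over $F$ and algebraic over $F(\beta)$. A branch point outside $I$ prevents at most one element of $I$ from being free. So at most $2t$ branch points are not free.

Let $U \subset \PP^1$ be the complement of the branch points. Suppose $y_j(x) = \beta$ with $x \in Y$ and $\beta$ free. Then $x$ is not defined over $F$, so $y_j$ is unramified at $x$. For $l \neq j$ the value $y_l(x)$ is different from $\beta$, transcendental over $F$ and algebraic over $F(\beta)$. Hence $y_l(x) \in U$.

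Let $\Pi \subset \pi_1(U)$ be the normal subgroup generated by the loops around the free branch points, and let $Y^\circ = \bigcap y_j^{-1}(U)$. We claim that the image of $\pi_1(Y^\circ) \ra \pi_1(U)^r$ contains $\Pi^r$. Choose a general base point in $Y^\circ$. The $j$-th factor $\Pi$ is generated by loops which follow a path, turn around a free point $\beta$ on a small circle, and return. We may assume that the path avoids the critical values of $y_j$ and the finite set $y_j(Y \setminus Y^\circ)$. Then the loop lifts to a loop of the same kind in $Y^\circ$, around a point $x$ over $\beta$. For $l \neq j$ its image under $y_l$ is contractible in $U$, because $y_l(x) \in U$. This proves the claim.

If $n > 2t$, the group $\Pi$ maps onto $G$. By the claim, the normalization $\widetilde Y$ of $Y \times_{(\PP^1)^r} Z^r$ is then connected. The maps $z_j$ factor through a map $\widehat C \ra \widetilde Y$ of degree at most $\delta$, followed by the projections $p_j: \widetilde Y \ra Z$. So $z_{j*}z_l^*$ is a multiple of $p_{j*}p_l^*$. The $j$-th factor of $G^r$ acts on $\widetilde Y$ and leaves $p_l$ invariant. Hence the image of $p_{j*}p_l^*$ is fixed by $G$, and so it is zero. This is (a).

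Let $Z^\circ = \pi^{-1}(U)$. The group $\pi_1(Z^\circ)/(\Pi \cap \pi_1(Z^\circ))$ is isomorphic to $\pi_1(U)/\Pi$, which is generated by $2t$ elements. By the claim, the cokernel of $H_1(\widetilde Y,\ZZ) \ra H_1(Z,\ZZ)^r$ is generated by $2tr$ elements. The cokernel of $H_1(\widehat C,\ZZ) \ra H_1(\widetilde Y,\ZZ)$ has order at most $\delta$. So $n_0 = 2tr + \delta$ will do.
\end{proof}

\subsection{Proof of Theorem \ref{thm:corr}}
We call a quantity {\it bounded} if it has a bound depending only on $G$, $S$, $d$ and $M$, once $n$ is large.

Apply \eqref{eq:hyp} to the generic point of $Z$. We obtain a connected Galois covering $p: B \ra Z$, about whose degree we know nothing, and divisors $D_\lambda$ on $C$ over $\CC(B)$ which represent the classes \eqref{eq:hyp}. Each $D_\lambda$ is the difference of two sums of $d$ maps $B \ra C$, and
\begin{equation}\label{eq:D}
(D_\lambda)_* = \nu f^\dagger u_\lambda p_*.
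\end{equation}

{\it Step 1: The gonality of $C$ is bounded.} Every conjugate of $D_\lambda$ under $\Gal(B/Z)$ is linearly equivalent to $D_\lambda$. If one of them differs from $D_\lambda$, then $C$ has gonality at most $2d$ over an extension of $\CC$, and hence over $\CC$. Otherwise choose $\lambda$ with $f^\dagger u_\lambda \neq 0$. Then $D_\lambda$ contains a nonconstant map with at most $d$ conjugates. So $C$ is dominated by a covering of $Z$ of degree at most $d$, and its gonality is at most $d|G|$.

\smallskip
{\it Step 2: The degrees can be bounded.} Let $\psi: \widetilde C \ra C$ be the Galois closure of a map $C \ra \PP^1$ of least degree. The group $\Gamma = \Gal(\widetilde C/\PP^1)$ has bounded order. Put $\tilde f = f\psi_*$. Let $\varepsilon$ be the sum of the primitive central idempotents of $\QQ[\Gamma]$ whose image in $J\widetilde C$ has dimension at least $c_0n$. By Lemma \ref{lem:factors} there is no nonzero homomorphism from $JX$ to the image of one of the others. Hence $\varepsilon \tilde f^\dagger = \tilde f^\dagger$.

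After enlarging $B$, the divisor $\psi^*D_\lambda$ is a sum of maps $B \ra \widetilde C$. Omit the constant ones, multiply by $|\Gamma|\varepsilon \in \ZZ[\Gamma]$, and call the result $E_\lambda$. Then $|E_\lambda|$ is bounded, $\varepsilon E_\lambda = E_\lambda$, and \eqref{eq:D} gives
\begin{equation}\label{eq:E}
(E_\lambda)_* = \nu|\Gamma|\, \tilde f^\dagger u_\lambda p_*.
\end{equation}
For $\sigma \in \Gal(B/Z)$ the sum $E_\lambda\circ\sigma - E_\lambda$ induces the zero homomorphism. For large $n$ it is therefore zero, by Lemma \ref{lem:trace} with $R = c_0n$. So $\Gal(B/Z)$ permutes the boundedly many maps occurring in the $E_\lambda$. Dividing $B$ by the kernel of this action, we may assume that $\deg p$ is bounded. Equation \eqref{eq:E} remains valid.

The eigenvalues of $\tilde f\tilde f^\dagger$ and $u_\lambda u_\lambda^\dagger$ are bounded, and $\dim JX \leq |S||G|n$. By \eqref{eq:E}, the trace of $(E_\lambda)_*(E_\lambda)_*^\dagger$ is at most a bounded multiple of $n$. A second application of Lemma \ref{lem:trace} shows that all maps occurring in the $E_\lambda$ have bounded degree.

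\smallskip
{\it Step 3: A normal form for $f$.} Dualizing \eqref{eq:E} and applying $p_*$, we see that $u_\lambda^\dagger\tilde f$ is a rational multiple of $p_*(E_\lambda)_*^\dagger$. By \eqref{eq:u} and \eqref{eq:h} we have $\tilde f = \sum_\lambda u_{h^{-1}\lambda}u_\lambda^\dagger \tilde f$. Moreover $\tilde f\psi^* = (\deg \psi) f$. Hence
$$
f = \sum_i u_{v_i}\, p_*\, x_i^*,
$$
with vectors $v_i \in V$ and a bounded number of nonconstant maps $x_i: B \ra C$ of bounded degree.

Let $\rho: \widehat C \ra C$ be a connected Galois covering of bounded degree which dominates all the $x_i$, and let $\Delta$ be its group. Then $x_i^*\rho_* = \sum_\tau \tau_*$, where $\tau$ runs through the maps $\widehat C \ra B$ with $x_i\tau = \rho$. So $f\rho_*$ is a sum of terms $u_vz_*$, taken over the family of pairs $(z,v) = (p\tau,v_i)$. This family is stable under $\Delta$.

By \eqref{eq:u} the pairs $(zg,v)$ and $(z,gv)$ give the same term, and we identify them. Two maps $\widehat C \ra Z$ with the same composition with $\pi$ differ by an element of $G$. So we can add up the pairs with the same $\pi z$, and we obtain
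\begin{equation}\label{eq:normal}
f\rho_* = \sum_{j=1}^r u_{w_j} z_{j*},
\end{equation}
where $w_j \in V$ and the functions $\pi z_j$ are distinct. Both $r$ and the degrees of the $z_j$ are bounded. The group $\Delta$ permutes the pairs $(z_j,w_j)$, up to the above identification.

\smallskip
{\it Step 4: Conclusion.} Lemma \ref{lem:indep} applies to the $z_j$, with a bounded $n_0$. Since $f\rho_*$ is a homomorphism, the map
$$
(u_{w_1}, \ldots, u_{w_r}): H_1(Z,\ZZ)^r \ra H_1(X,\QQ/\ZZ)
$$
vanishes on the image of $H_1(\widehat C,\ZZ)$. By Lemma \ref{lem:indep} (b) its image is generated by $n_0$ elements, and so is every subgroup of its image. For large $n$, Lemma \ref{lem:integral} implies that all $w_j$ lie in $L$.

By Lemma \ref{lem:indep} (a), \eqref{eq:u} and \eqref{eq:normal},
$$
|\Delta|\, ff^\dagger = \sum_{j=1}^r \deg z_j \cdot |G_{w_j}| \cdot a_{w_j}.
$$
Indices in the same orbit of $\Delta$ give equal terms. Let $\Delta_j$ be the stabilizer of $j$. For $\sigma \in \Delta_j$ we have $z_j\sigma = z_jg$ with $gw_j = w_j$. So the map $\widehat C \ra Z/G_{w_j}$ is $\Delta_j$-invariant, and its degree $\deg z_j \cdot |G_{w_j}|$ equals $|\Delta_j|\,n_j$ for a positive integer $n_j$. It follows that
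$$
ff^\dagger = \sum_j n_j\, a_{w_j},
$$
where $j$ runs through representatives of the orbits of $\Delta$. \qed

\section{The degeneration}\label{S:4}

\subsection{Splitting off branch points}
The components of the Hurwitz spaces of $G$-coverings are defined over $\overline \QQ$. They correspond to the classes of generating tuples up to simultaneous conjugation and the braid moves $(x,y) \mapsto (xyx^{-1},x)$; see \cite{fv}. The following lemma is a variant of an argument of Conway and Parker (compare \cite[Appendix]{fv} and \cite[Section 3]{evw}).

\begin{lem}\label{lem:braid}
Let $n \geq |G|^2$ and $k \geq 1$, and consider a generating tuple which is $(n + k|G|^2)$-branched.

{\em (a)} It is braid equivalent to a concatenation $(\mathbf v, \mathbf u_1, \ldots, \mathbf u_k)$ of generating tuples, where $\mathbf v$ is $n$-branched and each $\mathbf u_i$ has length at most $|G|^2$.

{\em (b)} If we drop the bound on the length of $\mathbf u_1$, we can achieve that $\mathbf v$ has length at most $2|G|n$.
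\end{lem}

\begin{proof}
By the {\it block} of $\gamma$ we mean the tuple consisting of $\gamma$ repeated $\mathrm{ord}(\gamma)$ times. Suppose a conjugacy class occurs more than $|G|^2$ times in a generating tuple. Then one of its elements $\gamma$ occurs more than $\mathrm{ord}(\gamma)$ times. Moving these entries to the right end, we obtain a generating tuple followed by the block of $\gamma$. A block has product $1$. So it can pass any entry $x$ without changing $x$, and in doing so it either stays the same or is conjugated by $x^{\pm1}$, as we choose. Hence we can split off the block of any element of the class, and what remains is a generating tuple.

Now split off one block for every element of every class which occurs at least $n + k|G|^2$ times in the given tuple. Together these blocks form a generating tuple of length at most $|G|^2$. Doing this $k$ times gives (a). For (b), continue to split off blocks from $\mathbf v$ and add them to $\mathbf u_1$, as long as some class occurs at least $n + |G|$ times in $\mathbf v$.
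\end{proof}

\subsection{The family}\label{ss:family}
Let $\pi$ be generic, with tuple $(\mathbf v, \mathbf u_1, \ldots, \mathbf u_k)$ as in the lemma. Choose complex numbers $\beta_l$, one for each entry of $\mathbf v$, numbers $\delta_{il}$, one for each entry of $\mathbf u_i$, and numbers $q_1, \ldots, q_k$, all algebraically independent over $\QQ$. Let $Z'$ be the covering with tuple $\mathbf v$ and branch points $\beta_l$, and $Z_i$ the covering with tuple $\mathbf u_i$ and branch points $\delta_{il}$. These curves and their quotients $X' = Z' \times_G S$ and $X_i = Z_i \times_G S$ are defined over
$$
F = \overline{\QQ(\beta_l,\delta_{il})}.
$$

Glue the fibre of $Z_i$ over $\infty$ equivariantly to the fibre of $Z'$ over $q_i$, identifying a point $z_i^\infty \in Z_i$ with a point $z_i \in Z'$. The result is a $G$-covering of the fibre $t=0$ of the blow-up of $\PP^1 \times \mathbb A^1_t$ at the points $(q_i,0)$, and it is \'etale at the nodes. For small $t$ it extends to a family of $G$-coverings with branch points $\beta_l$ and $q_i + t\delta_{il}$. For a suitable gluing the general member has the given tuple.

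Over $\CC((t))$ these branch points are algebraically independent over $\QQ$. So the generic fibre of the family and $\pi$ are generic points of the same component of a Hurwitz space over $\overline\QQ$. Let $F_0$ be the algebraic closure of the field generated by the branch points of $\pi$. It follows that some embedding of $F_0$ into $\overline{\CC((t))}$ carries $\pi$ to the geometric generic fibre. Endomorphisms of $JX$ are defined over $F_0$, and an effective cycle on $JX$ can be specialized to one over $F_0$ with the same endomorphism.

We may therefore regard $X$ as the generic fibre of the family over $K = \CC((t^{1/\ell}))$, with $\ell$ so divisible that the objects under consideration are defined over $K$ and have semistable reduction. The special fibre is $X' \cup X_1 \cup \cdots \cup X_k$, and all its nodes have thickness $\ell$.

\subsection{Homomorphisms of semistable Jacobians}
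We recall some facts from \cite[Expos\'e IX]{sga} and \cite[Chapter 9]{blr}; see also \cite[Chapter III]{fc}. Let $C$ be a possibly disconnected curve over $K$ with a semistable model. Let $C_v$ be the normalized components of the special fibre and $\cG_C$ its dual graph, in which an edge $e$ has length equal to the thickness $\ell_e$ of its node. The identity component of the reduction of $JC$ is an extension of $\prod JC_v$ by a torus with character group $H_1(\cG_C,\ZZ)$. The extension is given by the homomorphism
$$
\partial: H_1(\cG_C,\ZZ) \ra \prod JC_v .
$$
Here the $v$-component of $\partial\mu$ is the class of $\sum \mu_e p_e$, where $e$ runs through the oriented edges leaving $v$ and $p_e \in C_v$ is the point belonging to $e$. The monodromy pairing on $H_1(\cG_C,\ZZ)$ is $\langle \mu,\mu' \rangle = \sum_e \ell_e\mu_e\mu'_e$.

A homomorphism $f: JC \ra JX$ over $K$ induces a homomorphism $f_0$ between the abelian parts and a map $f^\sharp: H_1(\cG_X,\ZZ) \ra H_1(\cG_C,\ZZ)$. They satisfy
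\begin{equation}\label{eq:funct}
(f^\dagger)_0 = f_0^\dagger, \qquad \partial f^\sharp\lambda = f_0^\dagger\,\partial\lambda, \qquad \langle f^\sharp\lambda,\mu \rangle = \langle \lambda, (f^\dagger)^\sharp\mu \rangle.
\end{equation}

In our family $H_1(\cG_X,\ZZ)$ is the sum of $k$ copies of $\ZZ^S \cap V$, and the monodromy pairing is $\ell$ times the standard one. For $\lambda$ in the $i$-th copy we have
\begin{equation}\label{eq:ext}
\partial\lambda = \big(u_\lambda(z_i),\, -u_\lambda(z_i^\infty)\big) \in JX' \times JX_i,
\end{equation}
and the other components are zero. The second component is defined over $F$. An element $a \in \cH$ acts on $JX'$ and on each $JX_i$ by the Hecke action, and $a^\sharp$ is the transpose of $a$ on each copy.

\begin{prop}\label{prop:end}
If $N$ is sufficiently large and $\pi$ is generic and $N$-branched, then $\End_\QQ(JX) = \cH$.
\end{prop}

\begin{proof}
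We use Lemma \ref{lem:braid} (a) with $k=1$. Let $f \in \End(JX)$, and let $f' \in \End(JX')$ be the corresponding block of $f_0$. By \eqref{eq:funct} and \eqref{eq:ext}, for $\lambda \in \ZZ^S \cap V$ the point
$$
u_{f^\sharp\lambda}(z_1) - f'^\dagger(u_\lambda(z_1)) \in JX'
$$
is defined over $F$. The point $z_1$ is not defined over $F$. So the map $u_{f^\sharp\lambda} - f'^\dagger u_\lambda$ is constant on $Z'$, that is, $u_{f^\sharp\lambda} = f'^\dagger u_\lambda$ on $JZ'$. Since $w \mapsto u_w$ is injective, \eqref{eq:u} shows that $f^\sharp$ commutes with $G$.

After multiplying $f$ by an integer and subtracting an element of $\cH$, we may therefore assume $f^\sharp = 0$. Then $f'^\dagger u_\lambda = 0$ for all $\lambda$, so $f' = 0$. Hence $f$ has rank at most $|S| + 2\dim JX_1$ on the Lie algebra of the special fibre. This number is bounded independently of $N$. The algebra $\End_\QQ(JX)$ is semisimple, so it contains an element $g$ such that $fg$ is an idempotent with the same image as $f$. An idempotent has the same rank on the Lie algebras of both fibres. So $\dim \im f$ is bounded, and $f = 0$ by Lemma \ref{lem:factors}.
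\end{proof}

The next lemma gives the bound $d$ needed in Theorem \ref{thm:corr}. Its proof uses the degree of a harmonic map from a metric graph to a circle, a notion familiar from tropical geometry.

\begin{lem}\label{lem:flux}
Let $f: JC \ra JX$ be a homomorphism over $K$ with $ff^\dagger = a \in \cH$ and $a \leq M$. Consider $\lambda \in \Phi$ as an element of any one of the $k$ summands of $H_1(\cG_X,\ZZ)$. Then for every $v$ the $v$-component of $\partial f^\sharp\lambda$ lies in $D_{2M}(C_v)$.
\end{lem}

\begin{proof}
Put $\mu = f^\sharp\lambda$. By \eqref{eq:funct} we have $\langle \mu,\mu' \rangle \in \ell\ZZ$ for all $\mu' \in H_1(\cG_C,\ZZ)$, and
$$
\langle \mu,\mu \rangle = \ell\,(\lambda,a\lambda) \leq 2M\ell.
$$
By the first property there is a continuous map $\phi: \cG_C \ra \RR/\ell\ZZ$ which is affine with slope $\mu_e$ on every edge $e$. For $\theta \in \RR/\ell\ZZ$ not the image of a vertex, let $d(\theta)$ be the sum of the absolute values of the slopes at the points of $\phi^{-1}(\theta)$. Since $\mu$ is a cycle, the outgoing slopes at each vertex add up to zero. So $d(\theta)$ is a constant $d$. Integration over the circle gives $d\ell = \sum_e \ell_e\mu_e^2$, hence $d \leq 2M$.

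Taking $\theta$ slightly larger than $\phi(v)$, we see that the positive slopes leaving $v$ add up to at most $d$. This sum is the degree of the positive part of the divisor $\sum \mu_ep_e$, and also of its negative part.
\end{proof}

\subsection{Proof of Theorem A}
Fix $n \geq |G|^2$ so large that Theorem \ref{thm:corr} holds with $d = 2M$. Put
$$
\delta = M|S||G|n, \qquad k = 27\delta^3 + 1.
$$
Let $N \geq n + k|G|^2$ be so large that Proposition \ref{prop:end} holds.

Let $C$ be an effective $1$-cycle on $JX$ with $a = \alpha(C) \leq M$. Then $a \in \cH$. We represent the cycle by a map from a smooth curve, again called $C$, and denote by $f: JC \ra JX$ the induced homomorphism. We pass to the family of Section \ref{ss:family} for a splitting as in Lemma \ref{lem:braid} (b). The covering $Z'$ is generic and $n$-branched, and it has at most $2|G|n$ branch points. In particular $\dim JX' \leq |S||G|n$.

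Let $f_v: JC_v \ra JX'$ and $f_{vi}: JC_v \ra JX_i$ be the components of $f_0$. We consider only those $v$ for which $f_v \neq 0$. Let $\overline C_v$ be the normalization of the image of $C_v$ in $JX'$. Denote by $\psi_v: C_v \ra \overline C_v$ the induced covering, by $\nu_v$ its degree, and by $\bar f_v: J\overline C_v \ra JX'$ the homomorphism with $f_v = \bar f_v\psi_{v*}$. The equation $f_0f_0^\dagger = a$ gives
\begin{equation}\label{eq:sum}
a = \sum_v \nu_v\, \bar f_v\bar f_v^\dagger \qquad \mbox{in } \End(JX').
\end{equation}
The eigenvalues of $\bar f_v\bar f_v^\dagger$ are non-negative, not all zero, and they are the roots of a monic integral polynomial. So the largest of them is at least $1$. Hence $\nu_v \leq M$ and $\bar f_v\bar f_v^\dagger \leq M$.

Taking traces in \eqref{eq:sum}, we see that the images of the curves $\overline C_v$ in $JX'$ have total degree at most $\delta$ with respect to the theta divisor. So there are at most $\delta$ of them. Three times the theta divisor is very ample, so each has genus at most $9\delta^2$. A curve of genus $g \geq 1$ is defined over a field of transcendence degree at most $3g$. Hence all $\overline C_v$ are defined over an algebraically closed field $F_1$ with $F \subset F_1 \subset \CC$, whose transcendence degree over $F$ is at most $27\delta^3$.

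The $k$ numbers $q_i$ are algebraically independent over $F$. So there is an index $i$ with $q_i \notin F_1$. Consider $\lambda \in \Phi$ in the $i$-th summand of $H_1(\cG_X,\ZZ)$. By Lemma \ref{lem:flux}, \eqref{eq:funct} and \eqref{eq:ext},
$$
f_v^\dagger(u_\lambda(z_i)) - f_{vi}^\dagger(u_\lambda(z_i^\infty)) \in D_{2M}(C_v).
$$
Applying $\psi_{v*}$, we get
\begin{equation}\label{eq:generic}
\nu_v\,\bar f_v^\dagger(u_\lambda(z_i)) + \kappa_\lambda \in D_{2M}(\overline C_v), \qquad \kappa_\lambda = -\psi_{v*}f_{vi}^\dagger(u_\lambda(z_i^\infty)).
\end{equation}
Every homomorphism between abelian varieties defined over $F_1$ is itself defined over $F_1$. This applies to $\bar f_v$ and to $\psi_{v*}f_{vi}^\dagger: JX_i \ra J\overline C_v$. So \eqref{eq:generic} is a closed condition on the point $z_i \in Z'$ which is defined over $F_1$. Since $z_i$ is not defined over $F_1$, the condition holds at every point of $Z'$.

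Now Theorem \ref{thm:corr} applies to $Z'$ and $\bar f_v$. It shows that $\bar f_v\bar f_v^\dagger$ is a sum of elements $a_w$ with $w \in L$. By \eqref{eq:sum} the same holds for $a$ in $\End(JX')$. As $\cH$ acts faithfully on $JX'$, it holds in $\cH$, and therefore on $JX$. So $C$ has the same endomorphism, and the same class, as a sum of Hecke curves. \qed

\subsection{Prym-Tyurin varieties}

\begin{thm}\label{thm:exp}
Let $\pi$ be generic and $N$-branched, with $N$ as in Theorem A and Proposition \ref{prop:end}. Let $(P,\Xi)$ be a principally polarized abelian variety and $\iota: P \ra JX$ a homomorphism with $\iota^*\Theta \equiv q\Xi$, where $q \geq 1$. Let $e \in \cH$ be the symmetric idempotent with image $\iota(P)$, and let $m \geq 1$ satisfy $mq \leq M$. If $m$ times the minimal class of $P$ is effective, then
\begin{equation}\label{eq:frame}
mq\,e = a_{w_1} + \cdots + a_{w_r} \qquad \mbox{with } w_j \in L \cap eV.
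\end{equation}
If $\iota$ is an embedding, the converse holds as well.
\end{thm}

\begin{proof}
We have $\iota^\dagger\iota = q$ and $\iota\iota^\dagger = qe$. If $C$ is an effective cycle on $P$ with $\alpha(C) = m$, then $\alpha(\iota_*C) = mq\,e$. By Theorem A this is a sum of elements $a_{w_j}$ with $w_j \in L$. The $a_{w_j}$ are positive semidefinite, so the $w_j$ are orthogonal to the kernel of $e$.

Conversely, suppose that \eqref{eq:frame} holds and $P \subset JX$. As $u_{w_j} = eu_{w_j}$, the Hecke curves of the $w_j$ can be translated into $P$. Their sum $C$ satisfies $\iota\,\alpha(C)\,\iota^\dagger = m\,\iota\iota^\dagger$, and so $\alpha(C) = m$.
\end{proof}

The image of $X$ under $\iota^\dagger$ has endomorphism $\iota^\dagger\iota = q$. So $q$ times the minimal class is always effective, and the least effective multiple is at most $q$. Theorem B is therefore the case $M = q^2$ of Theorem \ref{thm:exp}.

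\section{Examples}\label{S:5}

\subsection{Absolutely irreducible representations}\label{ss:irr}
Let $W$ be a nontrivial absolutely irreducible rational representation of $G$ with an invariant scalar product. By Schur's lemma, for every $\lambda \in W$ we have
$$
\sum_{\lambda' \in G\lambda} \lambda' \otimes \lambda' = c(\lambda) \cdot 1_W, \qquad c(\lambda) = \frac{|G\lambda|\,(\lambda,\lambda)}{\dim W}.
$$
Take for $S$ the orbit of a vector $\omega \neq 0$, and put $q = c(\omega)$. The map
$$
i: W \ra V, \qquad \lambda \mapsto \big((\lambda,s)\big)_{s \in S}
$$
multiplies scalar products by $q$. Let $e$ be the orthogonal projection onto its image. Then $a_{i(\lambda)} = c(\lambda)\,q\,e$. Moreover $\Lambda = i^{-1}(L)$ is the dual of the lattice generated by the differences of elements of $S$. So condition \eqref{eq:frame} becomes
\begin{equation}\label{eq:c}
m = c(\lambda_1) + \cdots + c(\lambda_r) \qquad \mbox{with } \lambda_j \in \Lambda.
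\end{equation}
In the range of Proposition \ref{prop:end}, the image of $e$ in $JX$ has endomorphism algebra $e\cH e = \QQ$. In particular it is simple.

\subsection{Unimodular lattices}
For the root systems $D_n$, $E_6$ and $E_7$ we can quote the principal polarization from \cite{k}. For $E_8$ and the Leech lattice we use the following lemma. Related computations of polarizations can be found in \cite{k} and \cite{m}.

\begin{lem}\label{lem:unimod}
In the situation of Section \ref{ss:irr}, suppose that $S$ generates a unimodular lattice $\Lambda_0$ whose group of $G$-coinvariants is zero. Suppose that each local monodromy $\gamma$ of $\pi$ is an involution, and that $(1-\gamma)\Lambda_0$ is the kernel of $1+\gamma$ on $\Lambda_0$. Then $\Lambda = \Lambda_0$, and there are a principally polarized abelian variety $(P,\Xi)$ and an isogeny $\iota: P \ra \im e \subset JX$ with $\iota^*\Theta \equiv q\Xi$.

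If $G = W(E_8)$, $S$ is the set of roots and the local monodromies are reflections, then $\iota$ is an embedding.
\end{lem}

\begin{proof}
Since the coinvariants vanish, the differences of elements of $S$ generate $\Lambda_0$. Hence $\Lambda = \Lambda_0^* = \Lambda_0$.

Let $j: U \ra \PP^1$ be the complement of the branch points. Regard $\Lambda$ as a local system on $U$ and put $\cL = j_*\Lambda$. A lattice with an involution is a sum of trivial, sign and regular modules, and the hypothesis excludes the sign module. So near a branch point $\cL$ is the direct image of $\ZZ$ from a disjoint union of discs. It follows that the Verdier dual of $\cL$ is $j_*(\Lambda^*)[2] = \cL[2]$, and that $\cL/p\cL = j_*(\Lambda/p\Lambda)$ for every prime $p$.

The groups $H^0(\cL)$ and $H^2(\cL)$ are the invariants and the coinvariants of $\Lambda$, so they vanish. By duality, $H^1(\cL)$ is torsion free and its cup product is unimodular. The map $i_*: H^1(\cL) \ra H^1(X,\ZZ)$ multiplies the cup product by $q$, and its image spans the Hodge substructure $eH^1(X,\QQ)$. This defines $P$, $\Xi$ and $\iota$.

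For the last assertion we show that $i_*$ is injective modulo every prime $p$. The group $H^1(\cL)/p$ embeds into the group of classes in $H^1(U,\Lambda/p\Lambda)$ which are trivial near each branch point. Suppose such a class maps to zero in $H^1(U,\FF_p^S)$. Since $\Lambda/p\Lambda \ra \FF_p^S$ is injective, the class vanishes on $\pi^{-1}(U)$. So it comes from a cocycle $\xi: G \ra \Lambda/p\Lambda$ which is a coboundary on every subgroup generated by a reflection. On the reflections in the simple roots $\alpha_1, \ldots, \alpha_8$ it therefore takes values $t_l\alpha_l$ with $t_l \in \FF_p$. Choose $\lambda \in \Lambda$ with $(\lambda,\alpha_l) \equiv t_l$ for all $l$. Then $\xi(g) = \lambda - g\lambda$ for all $g \in G$, and the class is zero.
\end{proof}

\subsection{Weyl groups}
Let $G$ be the Weyl group of a root system in the following table and $W$ its reflection representation, normalized so that the roots have norm $2$. Let $\omega$ be a shortest nonzero weight; for $D_n$ we take the first fundamental weight.

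\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $D_n$, $n \geq 4$ & $E_6$ & $E_7$ & $E_8$ \\ \hline
$|S|$ & $2n$ & $27$ & $56$ & $240$ \\
$(\omega,\omega)$ & $1$ & $4/3$ & $3/2$ & $2$ \\
$q = c(\omega)$ & $2$ & $6$ & $12$ & $60$ \\ \hline
\end{tabular}
\end{center}
\smallskip

\noindent
Suppose $\pi$ has $b$ branch points and all its local monodromies are reflections. Then $P = \im e \subset JX$ is a Prym-Tyurin variety of exponent $q$ and of dimension $b/2 - \dim W$. In the first three cases this is Kanev's theorem \cite{k}, see also \cite[Section 5.1]{clrr}. For $E_8$ it is Lemma \ref{lem:unimod}.

\begin{cor}\label{cor:weyl}
Fix $m_0 \geq q$. If $b$ is sufficiently large and $\pi$ is generic, then for $1 \leq m \leq m_0$ the $m$-fold of the minimal class of $P$ is effective if and only if $q$ divides $m$. In particular the least exponent of $P$ is $q$.
\end{cor}

\begin{proof}
The reflections form one conjugacy class, so $\pi$ is $b$-branched. In all four cases the differences of elements of $S$ generate the root lattice, so $\Lambda$ is the weight lattice. The sum of the elements of an orbit in $\Lambda$ is an integral combination of characters of the Lie algebra, and $c(\lambda)$ is the corresponding combination of Dynkin indices. The greatest common divisor of the Dynkin indices of all representations is $2$, $6$, $12$ and $60$ respectively \cite[Section 2]{ls}. So all $c(\lambda)$ are divisible by $q = c(\omega)$. Now apply Theorem \ref{thm:exp} and \eqref{eq:c} with $M = m_0q$.
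\end{proof}

Some lower bound for $b$ is necessary, since a principally polarized abelian variety of dimension at most $3$ has exponent $1$.

In \cite[Section 5.2]{clrr} Prym-Tyurin varieties of exponents $6$ and $12$ are constructed from the rotation subgroups $G^+$ of $W(E_6)$ and $W(E_7)$. The sets $S$ are the same as above, and the inertia groups form one conjugacy class of subgroups of order $3$.

\begin{cor}
For a generic covering with sufficiently many branch points, the least exponent of these varieties is $6$, respectively $12$.
\end{cor}

\begin{proof}
At most two conjugacy classes of elements occur, and each of them generates $G^+$. So the covering is $N$-branched once $b \geq 2N$. Let $\lambda$ be a nonzero weight. Its stabilizer in the Weyl group is either trivial or contains a reflection. So its $G^+$-orbit is either free or equal to its orbit under the Weyl group. In both cases it has at least $|S|$ elements. As $(\lambda,\lambda) \geq (\omega,\omega)$, we get $c(\lambda) \geq q$, and \eqref{eq:c} has no solution with $1 \leq m < q$.
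\end{proof}

\subsection{The Leech lattice}
Let $\Lambda_0$ be the Leech lattice, $G = Co_0$ its automorphism group, and $S$ the orbit formed by its $196560$ shortest vectors. These have norm $4$ and generate $\Lambda_0$. So $q = 32760$. We use the following facts from \cite{cs} and \cite{atlas}. The group $G$ is perfect and acts irreducibly on $\Lambda_0/2\Lambda_0$. The quotient $G/\{\pm1\}$ is simple, and its proper subgroups have index at least $98280$. The involutions of trace $8$ form a conjugacy class, and the anti-invariant lattice of such an involution $\gamma$ is $\sqrt2E_8$.

It follows that this class generates $G$ and that $\Lambda_0$ has no coinvariants. The orthogonal projection of $\Lambda_0$ to the span of $\sqrt2E_8$ is the dual lattice $\frac12\sqrt2E_8$, so $(1-\gamma)\Lambda_0 = \sqrt2E_8$. Hence Lemma \ref{lem:unimod} applies to a covering with $b$ branch points of this type. It gives a principally polarized abelian variety $P$ of dimension $4b - 24$.

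\begin{cor}
If $b$ is sufficiently large and $\pi$ is generic, then $P$ is simple, and the least $m \geq 1$ for which $m$ times its minimal class is effective is $32760$.
\end{cor}

\begin{proof}
For $0 \neq \lambda \in \Lambda_0$ the group $G/\{\pm1\}$ acts transitively and nontrivially on the pairs $\pm\lambda'$ with $\lambda' \in G\lambda$. So $|G\lambda| \geq 196560$ and $c(\lambda) \geq q$. By Theorem \ref{thm:exp} and \eqref{eq:c}, no multiple smaller than $q$ is effective. The multiple $q$ is the class of the image of $X$.
\end{proof}

\end{document}
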